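\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\id}{id}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}

\begin{document}

\title{Pairs of rational maps with periodic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we show that, if $f$ and $g$ are rational maps of degree $d \geq 2$ other than power maps, Chebyshev maps and Latt\`{e}s maps, then every periodic curve for $(f, g)$ that is neither horizontal nor vertical has period at most $2d-2$, except when $d = 5$, where the bound is $12$. These bounds are attained in every degree. We also bound, in terms of $d$ alone, the number of multiplier spectra and conjugacy classes of maps related to $f$ by such a curve. Finally, we extend the theorem of Zieve and M\"{u}ller on decompositions of iterates from polynomials to rational maps.
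\end{abstract}

\maketitle

\section{Introduction}

Given rational maps $f_{1}, \dotsc, f_{m} \colon \Ch \rightarrow \Ch$ of degree at least $2$, we consider the map $(f_{1}, \dotsc, f_{m})$ that acts coordinatewise on $\Ch^{m}$. By a \emph{curve}, we mean an irreducible algebraic curve in $\Ch^{m}$ on which no coordinate is constant.

An irreducible subvariety $\mathcal{C}$ of $\Ch^{m}$ is \emph{periodic} if it is mapped onto itself by $(f_{1}^{\circ n}, \dotsc, f_{m}^{\circ n})$ for some $n \geq 1$, and the smallest such $n$ is its \emph{period}. For instance, the diagonal is periodic for $(f, g)$ exactly when $f^{\circ n} = g^{\circ n}$ for some $n \geq 1$, and the graph of a nonconstant rational map is periodic for $(f, f)$ exactly when this map commutes with an iterate of $f$.

\begin{definition}
Two rational maps $f$ and $g$ of degree at least $2$ are \emph{intertwined} if $(f, g)$ has a periodic curve.
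\end{definition}

Intertwined maps have the same degree. Our aim is to find out how large the periods can be and how many maps can be intertwined with a given one. A few maps must be set aside.

\begin{definition}
A rational map $f$ of degree $d \geq 2$ is \emph{exceptional} if it is conjugate to $z \mapsto z^{\pm d}$, or conjugate to $\pm T_{d}$ with $T_{d}$ the $d$th Chebyshev polynomial, or a Latt\`{e}s map. The last condition means that $f \circ p = p \circ \ell$ for a holomorphic self-map $\ell$ of a complex torus $\mathbb{T}$ and a nonconstant holomorphic map $p \colon \mathbb{T} \rightarrow \Ch$.
\end{definition}

\begin{remark}
If $f(z) = z^{2}$ and $\zeta$ is a root of unity of odd order $r$, then the curve $y = \zeta x$ is periodic for $(f, f)$ and its period is the order of $2$ modulo $r$. The periods are unbounded for the other exceptional maps as well (see~\cite{P2026}).
\end{remark}

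For non-exceptional polynomials, Ghioca and Nguyen~\cite{GN2017} bounded the periods in terms of the degree. For rational maps, Pakovich~\cite{P2026} recently obtained a non-effective bound that depends on the pair $(f, g)$, and he pointed out that no bound depending only on the degree was known. We determine the best possible one. Define \[ P(d) = \begin{cases} 2d -2 & \text{if } d \neq 5\\ 12 & \text{if } d = 5 \end{cases} \, \text{.} \]

\begin{theorem}
\label{theorem:period}
Assume that $f$ and $g$ are non-exceptional rational maps of degree $d \geq 2$. Then every periodic curve for $(f, g)$ has period at most $P(d)$. For every $d \geq 2$, there exist such maps for which the diagonal has period exactly $P(d)$.
\end{theorem}

The two examples mentioned above give the following immediate consequence.

\begin{corollary}
\label{corollary:commute}
Assume that $f$ is a non-exceptional rational map of degree $d \geq 2$.
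\begin{enumerate}
\item If $g$ is a rational map such that $f^{\circ n} = g^{\circ n}$ for some $n \geq 1$, then this equality holds for some $n \in \lbrace 1, \dotsc, P(d) \rbrace$.
\item A nonconstant rational map that commutes with an iterate of $f$ commutes with $f^{\circ n}$ for some $n \in \lbrace 1, \dotsc, P(d) \rbrace$.
\end{enumerate}
\end{corollary}

In higher dimension, we obtain a bound that does not depend on the number of factors.

\begin{corollary}
\label{corollary:higher}
Assume that $f_{1}, \dotsc, f_{m}$ are non-exceptional rational maps with degrees in $\lbrace 2, \dotsc, d \rbrace$. Then the period of every periodic irreducible subvariety of $\Ch^{m}$ on which no coordinate is constant divides the least common multiple of $1, \dotsc, \max\lbrace 2d -2, 12 \rbrace$.
\end{corollary}

We next count the maps intertwined with a given one. The \emph{multiplier spectrum} of $f$ is the sequence whose $n$th term is the unordered list of the multipliers of $f^{\circ n}$ at its fixed points, repeated according to their multiplicities.

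\begin{theorem}
\label{theorem:classes}
Assume that $f$ is a non-exceptional rational map of degree $d \geq 2$. Then the non-exceptional maps intertwined with $f$ have at most $\max\lbrace 2d -2, 60 \rbrace^{3}$ distinct multiplier spectra. They form a finite number of conjugacy classes, which is bounded in terms of $d$ only.
\end{theorem}

\begin{corollary}
\label{corollary:quadratic}
Two non-conjugate and non-exceptional quadratic rational maps are intertwined if and only if there exists $b \in \C^{*}$ such that each of them is conjugate to one of the maps \[ z \mapsto b \left( z +\frac{1}{z} \right) \, \text{,} \quad z \mapsto -b \left( z +\frac{1}{z} \right) \, \text{,} \quad z \mapsto b^{2} \frac{(z +1)^{2}}{z} \, \text{.} \]
\end{corollary}

If $f^{\circ n} = V \circ U$, then $U \circ V$ is intertwined with $f^{\circ n}$. Thus, to let the degree vary, one must understand how the iterates of $f$ decompose.

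\begin{theorem}
\label{theorem:decomposition}
For every $d \geq 2$, there exists $N \geq 1$ with the following property. If $f$ is a non-exceptional rational map of degree $d$ and $f^{\circ n} = V \circ U$ for some $n \geq 1$ and some rational maps $U, V$, then \[ U = U_{0} \circ f^{\circ i} \, \text{,} \quad V = f^{\circ j} \circ V_{0} \quad \text{and} \quad V_{0} \circ U_{0} = f^{\circ k} \] for some rational maps $U_{0}, V_{0}$ and some integers $i, j, k \geq 0$ with $k \leq N$.
\end{theorem}

\begin{corollary}
\label{corollary:julia}
Assume that $f$ is a non-exceptional rational map of degree $d \geq 2$. Consider the non-exceptional maps, of any degree, that have an iterate intertwined with an iterate of $f$. Up to M\"{o}bius transformations, their Julia sets are finite in number, and this number is bounded in terms of $d$ only.
\end{corollary}

Our proof of Theorem~\ref{theorem:decomposition} gives no value for $N$, which raises the following question.

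\begin{question}
Can one take $N = O(\log d)$ in Theorem~\ref{theorem:decomposition}, as for polynomials?
\end{question}

In~\cite{MS2014}, Medvedev and Scanlon described the invariant curves for pairs of polynomials. The bound on the periods in~\cite{GN2017} is $d^{2 d^{4}}/2$. Pakovich~\cite{P2025} replaced it by a bound that involves the symmetries of the Julia sets and is at most $d^{2}$. The polynomial case of the last assertion of Theorem~\ref{theorem:classes} is due to Favre and Gauthier~\cite[Theorem~3.46]{FG2022}. For polynomial counterparts of Corollary~\ref{corollary:julia}, see~\cite{P2025}.

In~\cite{P2020a} and~\cite{P2023a}, Pakovich described the invariant curves for pairs of rational maps and proved finiteness theorems for them, on which we rely. Passing from invariant to periodic curves replaces $d$ by an uncontrolled power of $d$, and this is the difficulty to overcome. The bound in~\cite{P2026} rests on a theorem of Beaumont~\cite{B}, which is the second part of Corollary~\ref{corollary:commute} with an exponent depending on $f$. We do not use this theorem. Bell, Ghioca and Tucker~\cite{BGT2015} gave bounds that depend on a field of definition and on a place of good reduction. Theorem~\ref{theorem:decomposition} was proved by Zieve and M\"{u}ller~\cite{ZM2008} for polynomials and by Pakovich~\cite{P2023b} for the rational maps that he calls tame.

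Our approach to Theorems~\ref{theorem:period} and~\ref{theorem:classes} shares the use of multipliers and of the fixed-point formula with Huguin's study~\cite{H2022} of quadratic maps with integer multipliers. There, a discreteness assumption and the holomorphic fixed-point formula leave finitely many possibilities for the multipliers, and the multipliers then identify the maps. Here, discreteness comes from a finite group of M\"{o}bius transformations that we attach to $f$. The fixed-point formula settles the sporadic cases: it shows that a tetrahedral candidate in degree $3$ is a Latt\`{e}s map, and it singles out the octahedral map responsible for $P(5) = 12$. The same group yields a finite list of multiplier spectra. Theorem~\ref{theorem:decomposition} uses different tools.

In Section~\ref{section:prelim}, we gather some facts about multipliers and semiconjugacies and we introduce the limit field of a rational map.

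In Section~\ref{section:proof}, we prove our results. We first examine the maps that normalize a finite group. We then reduce the study of periodic curves to these maps, and we end with decompositions of iterates.

\section{Some preliminaries}
\label{section:prelim}

We collect here the results that are used in Section~\ref{section:proof}.

\subsection{Fixed points and multipliers}

A rational map $f$ of degree $d \geq 2$ has $d +1$ fixed points and $2d -2$ critical points, counted with multiplicities. Suppose that its fixed points $z_{1}, \dotsc, z_{d +1}$ are distinct, with multipliers $\lambda_{1}, \dotsc, \lambda_{d +1}$. In any coordinate in which $\infty$ is not fixed, we have
\begin{equation}
\label{equation:index}
\frac{1}{z -f(z)} = \sum_{j = 1}^{d +1} \frac{1}{(1 -\lambda_{j}) (z -z_{j})} \, \text{,} \quad \text{and hence} \quad \sum_{j = 1}^{d +1} \frac{1}{1 -\lambda_{j}} = 1 \, \text{.}
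\end{equation}
The second identity is the holomorphic fixed-point formula. The first one shows that $f$ is determined by the pairs $(z_{j}, \lambda_{j})$.

\begin{proposition}[{\cite[Corollary~2.3]{McM1987}, \cite[Lemma~3.1]{M1993}}]
\label{proposition:mcmullen}
The number of conjugacy classes of non-Latt\`{e}s rational maps of degree $d$ with a given multiplier spectrum is bounded in terms of $d$. Two quadratic rational maps with the same multipliers at their fixed points are conjugate.
\end{proposition}

The idea of combining this with a statement like the next one is due to Pakovich~\cite{P2019}.

\begin{lemma}
\label{lemma:isospectral}
Suppose that $f$ and $g$ are rational maps of degree $d \geq 2$ and that \[ U \circ f = g \circ U \, \text{,} \quad V \circ g = f \circ V \, \text{,} \quad V \circ U = f^{\circ k} \, \text{,} \quad U \circ V = g^{\circ k} \] for some rational maps $U, V$ and some $k \geq 0$. Then $f$ and $g$ have the same multiplier spectrum.
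\end{lemma}

\begin{proof}
Fix $n \geq 1$. The maps $f^{\circ k}$ and $g^{\circ k}$ permute the fixed points of $f^{\circ n}$ and of $g^{\circ n}$, respectively, so $U$ induces a bijection between these two sets. Let $p$ be a fixed point of $f^{\circ n}$. If $p$ is not critical for $U$, then $U$ is a local conjugacy, which preserves the multiplier and the multiplicity. Otherwise, $p$ is critical for $f^{\circ k}$, and hence for $f^{\circ n}$. Comparing local degrees in $U \circ f^{\circ n} = g^{\circ n} \circ U$, we see that $U(p)$ is critical for $g^{\circ n}$. Both fixed points are then simple with multiplier $0$.
\end{proof}

\subsection{Semiconjugate and commuting maps}

We use the following standard facts (see~\cite{M2006}). A rational map is exceptional if and only if it is postcritically finite with a parabolic orbifold. In particular, a map is exceptional if and only if its iterates are, and the exceptional maps of degree $d$ form a constructible set. If $f \circ p = p \circ F$ with $p$ a nonconstant rational map and $F$ exceptional, then $f$ is exceptional.

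Following Pakovich, a rational map $F$ of degree at least $2$ is a \emph{generalized Latt\`{e}s map} if there is a function $\nu \colon \Ch \rightarrow \mathbb{Z}_{\geq 1}$ such that \[ \nu\left( F(z) \right) = \nu(z) \gcd\left( \deg_{z} F, \nu\left( F(z) \right) \right) \quad \text{for all } z \in \Ch \, \text{,} \] where the set $\lbrace \nu > 1 \rbrace$ is finite and nonempty and consists neither of one point nor of two points with different values of $\nu$. Exceptional maps are of this type. We need only the properties below, which are recalled in this form in~\cite[Section~2]{P2026}.

\begin{proposition}[{\cite[Theorem~2.7, Proposition~3.3 and Theorem~4.14]{P2023a}}]
\label{proposition:pakovich}
\leavevmode
\begin{enumerate}
\item If $F$ is not a generalized Latt\`{e}s map, then neither are its iterates.
\item If $F$ is not a generalized Latt\`{e}s map and $F \circ p = p \circ R$ with $p, R$ nonconstant rational maps, then $R \circ q = q \circ F$ for some nonconstant rational map $q$.
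\item If $f$ is non-exceptional, then there exist a map $F$ that is not a generalized Latt\`{e}s map and a Galois covering $\theta \colon \Ch \rightarrow \Ch$, possibly of degree $1$, such that $f \circ \theta = \theta \circ F$.
\end{enumerate}
\end{proposition}

We call such a pair $(F, \theta)$ a \emph{lift} of $f$.

\begin{proposition}[{\cite[Theorem~1.2]{P2020a}}]
\label{proposition:centralizer}
Assume that $F$ is non-exceptional. Then there exist finitely many rational maps $U_{1}, \dotsc, U_{s}$ such that every nonconstant rational map $U$ commuting with $F$ has the form $U_{j} \circ F^{\circ r}$ with $r \geq 0$.
\end{proposition}

Two distinct powers $U^{\circ a}$ of such a map $U$ must involve the same $U_{j}$. This gives Ritt's theorem~\cite{R1923}: we have $U^{\circ a} = F^{\circ b}$ for some $a \geq 1$ and $b \geq 0$.

Corollary~\ref{corollary:higher} requires the following consequence of~\cite{MS2014}.

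\begin{proposition}[{\cite[Lemma~4.2]{BGT2015}}]
\label{proposition:product}
Assume that $f_{1}, \dotsc, f_{m}$ are non-exceptional. Then every periodic irreducible subvariety of $\Ch^{m}$ on which no coordinate is constant is a product of periodic curves $\mathcal{C}_{j} \subset \Ch^{I_{j}}$, where the sets $I_{j}$ form a partition of $\lbrace 1, \dotsc, m \rbrace$.
\end{proposition}

Finally, denote by $\mathcal{J}_{f}$ the Julia set of a map $f$ of degree $d$ and by $\mu_{f}$ its measure of maximal entropy. The measure $\mu_{f}$ has continuous local potentials, its support is the perfect set $\mathcal{J}_{f}$, and $f^{*} \mu_{f} = d \mu_{f}$. Theorem~\ref{theorem:decomposition} uses a result of Levin.

\begin{proposition}[{\cite[Theorem~1]{L1990}; see also~\cite[Theorem~3.1]{JX2023}}]
\label{proposition:levin}
Assume that $f$ is non-exceptional and $W$ is a connected open set that meets $\mathcal{J}_{f}$. If $h_{n} \colon W \rightarrow \Ch$ are injective holomorphic maps that converge locally uniformly to the identity and satisfy $h_{n}^{*} \mu_{f} = \mu_{f}$ on $W$, then $h_{n} = \id$ for all large $n$.
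\end{proposition}

\subsection{The limit field of a rational map}

We now make a rational map invertible. The construction is the inversive closure of difference algebra.

Let $F$ be a rational map of degree $d \geq 2$. In an algebraic closure of $\C(x)$, choose elements $x_{0} = x, x_{1}, x_{2}, \dotsc$ with $F(x_{k +1}) = x_{k}$. The \emph{limit field} of $F$ is $L = \bigcup_{k} \C(x_{k})$, equipped with the $\C$-automorphism $\sigma$ given by $\sigma(x_{k}) = F(x_{k})$. Up to isomorphism, the triple $(L, \sigma, x)$ is characterized by the transcendence of $x$ and the relations \[ \sigma(x) = F(x) \quad \text{and} \quad L = \bigcup_{k \geq 0} \sigma^{-k}\left( \C(x) \right) \, \text{.} \]

A \emph{model} is a subfield $E$ of $L$ that strictly contains $\C$ and is finitely generated over $\C$. It lies in some $\C(x_{k})$, so $E = \C(w)$ for some $w$ by L\"{u}roth's theorem. Given two models $E$ and $E'$, set $[E : E'] = [E E' : E']/[E E' : E]$. For $\eta \in \Aut(L/\C)$, the number $\deg \eta = [E : \eta(E)]$ does not depend on $E$, and $\deg \colon \Aut(L/\C) \rightarrow \mathbb{Q}_{> 0}$ is a homomorphism. If $\eta(w) = R(w)$ for a rational map $R$, then $\deg \eta = \deg R$ and $\eta^{k}(w) = R^{\circ k}(w)$ for all $k \geq 0$. In particular, $\deg \sigma = d$.

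Nonconstant elements $y_{1}, \dotsc, y_{m}$ of $L$ are rational functions of some $x_{k}$, so they parametrize a curve, which we call their \emph{locus}. It depends only on the algebraic relations between the $y_{i}$. Hence it does not change if one applies the same element of $\Aut(L/\C)$ to all of them.

For $n \geq 1$, let $Z_{n}$ be the centralizer of $\sigma^{n}$ in $\Aut(L/\C)$, and define the groups \[ G_{n} = \left\lbrace \eta \in Z_{n} : \deg \eta = 1 \right\rbrace \quad \text{and} \quad G = \bigcup_{n \geq 1} G_{n} \, \text{.} \] They are normalized by $\sigma$. An element of $Z_{n}$ is determined by its value at $x$, since the elements $\sigma^{-n k}(x)$ generate $L$. The next lemma is a variant of the construction of a finite group from commuting maps in~\cite{P2021}.

\begin{lemma}
\label{lemma:finite}
If $F$ is non-exceptional, then $G_{n}$ is finite for all $n \geq 1$.
\end{lemma}

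\begin{proof}
Let $U_{1}, \dotsc, U_{s}$ be given by Proposition~\ref{proposition:centralizer} for $F^{\circ n}$, and let $\eta \in Z_{n}$. For $k$ large, we have $\sigma^{n k} \eta(x) = U(x)$ with $U$ a nonconstant rational map. As $\sigma^{n k} \eta$ commutes with $\sigma^{n}$, the map $U$ commutes with $F^{\circ n}$. Writing $U = U_{j} \circ F^{\circ n r}$, we get $\sigma^{n (k -r)} \eta(x) = U_{j}(x)$. Therefore, $\langle \sigma^{n} \rangle$ has index at most $s$ in $Z_{n}$. Since it meets $G_{n}$ trivially, $G_{n}$ is finite.
\end{proof}

\section{Proof of the results}
\label{section:proof}

Theorems~\ref{theorem:period} and~\ref{theorem:classes} will follow from an analysis of the group $G$, which we carry out first.

\subsection{Maps that normalize a finite group}

We say that a rational map $A$ \emph{normalizes} a finite group $\Gamma$ of M\"{o}bius transformations if there is an automorphism $\varphi$ of $\Gamma$ such that $A \circ u = \varphi(u) \circ A$ for all $u \in \Gamma$. In this case, the critical divisor of $A$ is invariant under $\Gamma$. The maps that commute with a polyhedral group were studied by Doyle and McMullen~\cite{DM1989}, and the two special maps met below belong to their classification.

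\begin{lemma}
\label{lemma:groups}
Assume that $A$ is a non-exceptional rational map of degree $d \geq 2$ that normalizes a finite group $\Gamma$. Then $\lvert \Gamma \rvert \leq \max\lbrace 2d -2, 60 \rbrace$, and $\lvert \Gamma \rvert \leq 2$ if $d = 2$. Moreover, for every $m \in \Gamma$, there exists $k \in \lbrace 1, \dotsc, P(d) \rbrace$ such that $(m \circ A)^{\circ k} = A^{\circ k}$.
\end{lemma}

\begin{proof}
Consider the permutation $T \colon u \mapsto m \circ \varphi(u)$ of $\Gamma$. By induction, $(m \circ A)^{\circ j} = T^{j}(\id) \circ A^{\circ j}$ for all $j \geq 0$. Let $k$ be the period of $\id$ under $T$. Then $(m \circ A)^{\circ k} = A^{\circ k}$ and $k \leq \lvert \Gamma \rvert$. We may assume that $\Gamma$ is nontrivial, and we go through the list of finite groups of M\"{o}bius transformations.

Suppose that $\Gamma$ is cyclic of order $r \geq 2$, or dihedral of order $2r$ with $r \geq 3$. In a suitable coordinate, its cyclic subgroup of order $r$ consists of rotations about $0$. This subgroup is preserved by $\varphi$, so $A$ maps $\lbrace 0, \infty \rbrace$ into itself. As $A$ is not of the form $z \mapsto c z^{\pm d}$, some $z_{0} \in \C^{*}$ is mapped to $0$ or $\infty$. The $r$ rotated images of $z_{0}$ lie in one fiber of $A$, so $r \leq d$. In the dihedral case, the other elements of $\Gamma$ exchange $0$ and $\infty$ and are permuted by $\varphi$, so $A(0) \neq A(\infty)$. The fiber of $z_{0}$ then also contains $0$ or $\infty$, which gives $r \leq d -1$. In both cases, $\lvert \Gamma \rvert \leq 2d -2$.

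Suppose that $\Gamma$ is a Klein four-group, and let us show that $d \geq 3$. If $d = 2$, some involution $u \in \Gamma$ fixes both critical points of $A$. Placing them at $0$ and $\infty$, we see that $u(z) = -z$ and that $A$ is even. This yields $\varphi(u) = \id$, which is impossible. Hence $\lvert \Gamma \rvert = 4 \leq 2d -2$.

Suppose finally that $\Gamma$ is isomorphic to $\mathfrak{A}_{4}$, $\mathfrak{S}_{4}$ or $\mathfrak{A}_{5}$. The sizes of its orbits in $\Ch$ are listed in Table~\ref{table:groups}. The critical divisor is a sum of orbits, so $2d -2$ is at least the smallest of these sizes, and in particular $d \geq 3$. The automorphism $\varphi$ is the conjugation by an element $s$ of $\mathfrak{S}_{4}$, $\mathfrak{S}_{4}$ or $\mathfrak{S}_{5}$, respectively, and $T^{j}(\id) = (m s)^{j} s^{-j}$. Thus, $k$ divides the least common multiple of the orders of $s$ and $m s$. These two elements both lie in $\Gamma$ if $\varphi$ is inner, and they are both odd permutations otherwise. This gives the bounds in Table~\ref{table:groups}. If $\varphi$ is not inner, then $k$ is at most the smallest size of an orbit, so $k \leq 2d -2$.

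Assume that $\varphi$ is inner. Then $B = s^{-1} \circ A$ commutes with $\Gamma$ and shares an iterate with $A$, so it is non-exceptional. Its divisor of fixed points is invariant under $\Gamma$, and hence $d +1$ is a sum of sizes of orbits. For $\mathfrak{A}_{5}$, we get $d \geq 11$. For $\mathfrak{S}_{4}$, we get $d = 5$ or $d \geq 7$. For $\mathfrak{A}_{4}$, we get $d = 3$ or $d \geq 5$. By Table~\ref{table:groups}, we have $k \leq P(d)$ unless $\Gamma \simeq \mathfrak{A}_{4}$ and $d = 3$.

In this last case, the fixed points of $B$ are simple and form one of the two orbits of size $4$. They have a common multiplier $\lambda$, and~\eqref{equation:index} reads $4/(1 -\lambda) = 1$, so $\lambda = -3$. In particular, they are not critical, so the critical points are simple and form the other orbit of size $4$. The stabilizer of a critical point $c$ has order $3$ and fixes only $c$ and one fixed point of $B$. It also fixes $B(c) \neq c$, so $B(c)$ is this fixed point. Therefore, $B$ is postcritically finite and its orbifold has signature $(2, 2, 2, 2)$. It is thus a Latt\`{e}s map, which is a contradiction. This completes the proof.
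\end{proof}

\begin{table}
\caption{Orbits of the polyhedral groups and upper bounds for the integer $k$ in the proof of Lemma~\ref{lemma:groups}.}
\label{table:groups}
$\begin{array}{|c|c|c|c|}
\hline
\Gamma & \text{Sizes of the orbits} & \varphi \text{ inner} & \varphi \text{ not inner}\\
\hline
\hline
\mathfrak{A}_{4} & 4, 6, 12 & k \leq 6 & k \leq 4\\
\hline
\mathfrak{S}_{4} & 6, 8, 12, 24 & k \leq 12 & \text{does not occur}\\
\hline
\mathfrak{A}_{5} & 12, 20, 30, 60 & k \leq 15 & k \leq 12\\
\hline
\end{array}$
\end{table}

The next two examples show that the bound $P(d)$ cannot be lowered.

\begin{example}
\label{example:dihedral}
Let $d \geq 2$ and $r = d -1$. Let $\zeta$ be a primitive $r$th root of unity and $c$ be a square root of $\zeta$. Define \[ f(z) = c z \, \frac{2 z^{r} -1}{2 -z^{r}} \quad \text{and} \quad g = \frac{1}{f} \, \text{.} \] The map $f$ has degree $d$. It fixes $0$ with a multiplier of modulus $\frac{1}{2}$, so it is not postcritically finite and hence not exceptional. We have $f(\zeta z) = \zeta f(z)$ and $f(1/z) = \zeta/f(z)$. It follows that $g^{\circ 2 j} = \zeta^{-j} f^{\circ 2 j}$ and $g^{\circ (2 j +1)} = \zeta^{j}/f^{\circ (2 j +1)}$ for all $j \geq 0$. Thus, $g$ is non-exceptional and the diagonal has period $2r = 2d -2$ for $(f, g)$.
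\end{example}

\begin{example}
\label{example:octahedral}
Let $\Gamma \simeq \mathfrak{S}_{4}$ be the group that preserves $\lbrace 0, \infty, \pm 1, \pm i \rbrace$. By~\eqref{equation:index}, a map of degree $5$ that commutes with $\Gamma$ must fix these six points with multiplier $-5$. The map \[ B(z) = z -6 \, \frac{z^{5} -z}{5 z^{4} -1} = \frac{z (z^{4} -5)}{1 -5 z^{4}} \] has these fixed points and multipliers. As they determine it, $B$ commutes with $\Gamma$. Its critical points are simple and form the orbit of size $8$. This orbit is the set of points fixed by an element of order $3$, so $B$ maps it into itself. Thus, $B$ has a periodic critical point and no totally ramified point, and hence it is non-exceptional. Choose $\alpha, \beta \in \Gamma$ of orders $4$ and $3$, and set $f = \alpha \circ B$ and $g = \beta \circ B$. These maps share an iterate with $B$, and $f^{\circ n} = g^{\circ n}$ if and only if $\alpha^{\circ n} = \beta^{\circ n}$. Therefore, the diagonal has period $12$ for $(f, g)$.
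\end{example}

\subsection{The periods of curves}

The following lemma is the main step. Although $G_{n}$ is defined in terms of $F^{\circ n}$, it is normalized by a map of degree $d$. The construction is analogous to the recoding that makes a finite group of automorphisms of a subshift act by permutations of symbols.

\begin{lemma}
\label{lemma:model}
Assume that $F$ is a non-exceptional rational map of degree $d \geq 2$, with limit field $(L, \sigma)$. Then the following hold.
\begin{enumerate}
\item We have $\lvert G \rvert \leq \max\lbrace 2d -2, 60 \rbrace$, and $\lvert G \rvert \leq 2$ if $d = 2$.
\item There is a model $E = \C(w)$ that contains $x$, is mapped into itself by $\sigma$ and by $G$, and on which $G$ acts faithfully.
\item For every $\tau \in \sigma G$, there exists $k \in \lbrace 1, \dotsc, P(d) \rbrace$ such that $\tau^{k} = \sigma^{k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
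Fix $n \geq 1$. By Lemma~\ref{lemma:finite}, the field $E$ generated by the elements $\gamma(x)$, with $\gamma \in G_{n}$, is a model, say $E = \C(w)$. It is preserved by $G_{n}$, which acts faithfully on it because $x \in E$. For $\gamma \in G_{n}$, the element $\gamma'' = \sigma \gamma \sigma^{-1}$ lies in $G_{n}$ and \[ \sigma\left( \gamma(x) \right) = \gamma''\left( F(x) \right) = F\left( \gamma''(x) \right) \in E \, \text{.} \] Hence $\sigma(E) \subset E$, so $\sigma(w) = A(w)$ for some rational map $A$ of degree $\deg \sigma = d$. Writing $x = p(w)$, we have $F \circ p = p \circ A$, so $A$ is non-exceptional.

For $\gamma \in G_{n}$, write $\gamma(w) = m_{\gamma}(w)$ with $m_{\gamma}$ a M\"{o}bius transformation. The map $\gamma \mapsto m_{\gamma}$ is an anti-isomorphism from $G_{n}$ onto a group $\Gamma$. Setting $\gamma' = \sigma^{-1} \gamma \sigma$ and evaluating $\gamma \sigma = \sigma \gamma'$ at $w$, we obtain $A \circ m_{\gamma} = m_{\gamma'} \circ A$. Thus, $A$ normalizes $\Gamma$, and Lemma~\ref{lemma:groups} shows that $G_{n}$ satisfies the bounds in~(1).

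Choose $n$ such that $\lvert G_{n} \rvert$ is maximal. For every $n' \geq 1$, the group $G_{n n'}$ contains both $G_{n}$ and $G_{n'}$. Hence $G = G_{n}$, which proves~(1) and~(2).

Finally, if $\tau = \sigma \gamma$ with $\gamma \in G$, then $\tau(w) = (m_{\gamma} \circ A)(w)$. By Lemma~\ref{lemma:groups}, we have $\tau^{k}(w) = \sigma^{k}(w)$ for some $k \in \lbrace 1, \dotsc, P(d) \rbrace$. The element $\sigma^{-k} \tau^{k}$ lies in $G$ and fixes $w$, so it is the identity. This proves~(3).
\end{proof}

It remains to realize periodic curves in the limit field.

\begin{lemma}
\label{lemma:embedding}
Assume that $f_{1}, \dotsc, f_{m}$ are non-exceptional rational maps with lifts $(F_{i}, \theta_{i})$, and that $\mathcal{C}$ is a periodic curve for $(f_{1}, \dotsc, f_{m})$. Let $(L, \sigma)$ be the limit field of $F_{1}$. Then there exist $y_{1}, \dotsc, y_{m} \in L$ and $\tau_{1} = \sigma, \tau_{2}, \dotsc, \tau_{m} \in \sigma G$ such that \[ \tau_{i}(y_{i}) = F_{i}(y_{i}) \quad \text{and} \quad L = \bigcup_{k \geq 0} \tau_{i}^{-k}\left( \C(y_{i}) \right) \] for all $i$, and such that $\mathcal{C}$ is the locus of $\theta_{1}(y_{1}), \dotsc, \theta_{m}(y_{m})$.
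\end{lemma}

\begin{proof}
The preimage of $\mathcal{C}$ under $(\theta_{1}, \dotsc, \theta_{m})$ is a finite union of curves, each of which is mapped onto $\mathcal{C}$. An iterate of $(F_{1}, \dotsc, F_{m})$ maps this finite set of curves into itself. Hence one of them is mapped onto itself by $(F_{1}^{\circ n}, \dotsc, F_{m}^{\circ n})$ for some $n \geq 1$. On its normalization $X$, we obtain a map $R \colon X \rightarrow X$ and coordinate functions $p_{i}$ with $F_{i}^{\circ n} \circ p_{i} = p_{i} \circ R$. The maps $F_{i}$ therefore have the same degree $d$, and $\deg R = d^{n} \geq 2$, so $X$ has genus at most $1$. As $F_{1}^{\circ n}$ is not a Latt\`{e}s map, we may assume that $X = \Ch$. Note that $R$ is non-exceptional.

Let $(L', \rho, t)$ be the limit field of $R$, and set $y_{i} = p_{i}(t)$. Then $\rho(y_{i}) = F_{i}^{\circ n}(y_{i})$ and $\mathcal{C}$ is the locus of the elements $\theta_{i}(y_{i})$. By Proposition~\ref{proposition:pakovich}, there is a nonconstant rational map $q_{i}$ with $R \circ q_{i} = q_{i} \circ F_{i}^{\circ n}$. The map $q_{i} \circ p_{i}$ commutes with $R$, so $(q_{i} \circ p_{i})^{\circ a} = R^{\circ b}$ for some $a \geq 1$ and $b \geq 0$ by Ritt's theorem. Consequently, $\rho^{b}(t) = R^{\circ b}(t)$ lies in $\C(y_{i})$, and hence \[ L' = \bigcup_{k \geq 0} \C(y_{i, k}) \, \text{,} \quad \text{where} \quad y_{i, k} = \rho^{-k}(y_{i}) \, \text{.} \]

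Since $y_{i, k} = F_{i}^{\circ n}(y_{i, k +1})$, the substitutions $y_{i, k} \mapsto F_{i}(y_{i, k})$ are compatible and define a $\C$-endomorphism $\tau_{i}$ of $L'$. We have $\tau_{i}^{n} = \rho$, so $\tau_{i}$ is an automorphism and $(L', \tau_{i}, y_{i})$ is the limit field of $F_{i}$. Identify $(L', \tau_{1}, y_{1})$ with $(L, \sigma, x)$. Each $\tau_{i}$ has degree $d$ and commutes with $\sigma^{n} = \tau_{i}^{n}$, so $\sigma^{-1} \tau_{i} \in G$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:period} and Corollary~\ref{corollary:higher}]
In the notation of Lemma~\ref{lemma:embedding}, the image of $\mathcal{C}$ under $(f_{1}^{\circ k}, \dotsc, f_{m}^{\circ k})$ is the locus of the elements \[ f_{i}^{\circ k}\left( \theta_{i}(y_{i}) \right) = \tau_{i}^{k}\left( \theta_{i}(y_{i}) \right) \, \text{.} \] It equals $\mathcal{C}$ as soon as $\tau_{i}^{k} = \sigma^{k}$ for all $i$. By Lemma~\ref{lemma:model}, for each $i \geq 2$, we have $\tau_{i}^{k_{i}} = \sigma^{k_{i}}$ for some $k_{i} \in \lbrace 1, \dotsc, P(d) \rbrace$, where $d$ is the common degree of the maps. Thus, the period of $\mathcal{C}$ divides the least common multiple of $k_{2}, \dotsc, k_{m}$. For $m = 2$, this is the bound in Theorem~\ref{theorem:period}, and it is attained by Examples~\ref{example:dihedral} and~\ref{example:octahedral}. For arbitrary $m$, it gives Corollary~\ref{corollary:higher} by Proposition~\ref{proposition:product}.
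\end{proof}

\subsection{The multipliers of intertwined maps}

In this subsection, we fix a non-exceptional map $f$ of degree $d$ and a lift $(F, \theta)$ of $f$. We let $(L, \sigma)$ be the limit field of $F$ and $E = \C(w)$ be the model given by Lemma~\ref{lemma:model}. Fixed fields are denoted by superscripts.

\begin{lemma}
\label{lemma:fixed}
Assume that $g$ is non-exceptional and intertwined with $f$. Then there exist $z \in L$, $\tau \in \sigma G$ and a subgroup $H$ of $G$ normalized by $\tau$ such that \[ \tau(z) = g(z) \quad \text{and} \quad \bigcup_{k \geq 0} \tau^{-k}\left( \C(z) \right) = L^{H} = \bigcup_{k \geq 0} \tau^{-k}\left( E^{H} \right) \, \text{.} \]
\end{lemma}

\begin{proof}
Choose a lift $(F_{2}, \theta_{2})$ of $g$, and let $y = y_{2}$ and $\tau = \tau_{2}$ be given by Lemma~\ref{lemma:embedding}. Set $z = \theta_{2}(y)$, so that $\tau(z) = g(z)$, and let $L_{g}$ be the increasing union of the fields $\tau^{-k}(\C(z))$. As $\theta_{2}$ is a Galois covering, $L_{g}(\tau^{-k}(y))$ is a Galois extension of $L_{g}$ of degree at most $\deg \theta_{2}$ for every $k \geq 0$. These fields increase and their union is $L$, so $L/L_{g}$ is a finite Galois extension.

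Set $H = \Gal(L/L_{g})$. This finite group is normalized by $\tau$ because $\tau(L_{g}) = L_{g}$, so it is centralized by a positive power of $\tau$. By Lemma~\ref{lemma:model}, it is then centralized by a positive power of $\sigma$. Its elements have finite order, and hence degree $1$. Thus, $H \subset G$. Finally, $L$ is the union of the fields $\tau^{-k}(E)$, since $\tau(E) \subset E$, $x \in E$ and $\tau$ shares a positive power with $\sigma$. Taking the elements fixed by $H$ gives the last equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:classes}]
Consider a pair $(\tau, H)$, where $\tau \in \sigma G$ and $H$ is a subgroup of $G$ normalized by $\tau$. Then $\tau$ maps $E^{H}$ into itself. Write $E^{H} = \C(v)$ and $\tau(v) = g_{\tau, H}(v)$, with $g_{\tau, H}$ a rational map of degree $d$. Every finite group of M\"{o}bius transformations is generated by two elements, so there are at most $\lvert G \rvert^{3}$ such pairs.

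Let $g$ be non-exceptional and intertwined with $f$, and let $z, \tau, H$ be given by Lemma~\ref{lemma:fixed}. For $k$ large, we have $\tau^{k}(z) = U(v)$ and $\tau^{k}(v) = V(z)$ for some rational maps $U$ and $V$. Applying $\tau$ and $\tau^{k}$ to these relations, we obtain \[ U \circ g_{\tau, H} = g \circ U \, \text{,} \quad V \circ g = g_{\tau, H} \circ V \, \text{,} \quad U \circ V = g^{\circ 2 k} \, \text{,} \quad V \circ U = g_{\tau, H}^{\circ 2 k} \, \text{.} \] By Lemma~\ref{lemma:isospectral}, the maps $g$ and $g_{\tau, H}$ have the same multiplier spectrum. The theorem now follows from Lemma~\ref{lemma:model} and Proposition~\ref{proposition:mcmullen}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:quadratic}]
Let $d = 2$, so that $\lvert G \rvert \leq 2$. By the previous proof and Proposition~\ref{proposition:mcmullen}, every non-exceptional map intertwined with $f$, including $f$ itself, is conjugate to some $g_{\tau, H}$. If $G$ is trivial, there is only one such map. Otherwise, we may assume that $G$ acts on $E$ by $w \mapsto \pm w$. Then $\sigma(w) = A(w)$ with $A$ an odd quadratic map. After a change of coordinate $w \mapsto c w^{\pm 1}$, we have $A(w) = b (w +1/w)$ with $b \in \C^{*}$. For $H$ trivial, the maps $g_{\tau, H}$ are $A$ and $-A$. For $H = G$, we can take $v = w^{2}$, and both choices of $\tau$ give $v \mapsto b^{2} (v +1)^{2}/v$.

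Conversely, $A$ and $-A$ have the same second iterate, and $w \mapsto w^{2}$ semiconjugates each of them to the third map. Hence the three maps are pairwise intertwined.
\end{proof}

\subsection{Decompositions of iterates}

For $j \geq 0$, set \[ \Delta_{j}(f) = \left\lbrace (z, z') \in \Ch^{2} : f^{\circ j}(z) = f^{\circ j}(z') \right\rbrace \, \text{.} \] The genus of a curve always means its geometric genus.

\begin{lemma}
\label{lemma:genus}
For every $d \geq 2$, there exists $J \geq 1$ such that, for every non-exceptional map $f$ of degree $d$, each component of $\Delta_{J}(f)$ that is not contained in $\Delta_{J -1}(f)$ has genus at least $2$.
\end{lemma}

\begin{proof}
First, fix $f$, and let us show that $\bigcup_{j} \Delta_{j}(f)$ contains only finitely many components of genus at most $1$. Choose eight disjoint open disks that meet $\mathcal{J}_{f}$. Let $\mathcal{C}$ be such a component of $\Delta_{j}(f)$, and let $p$ and $q$ be the coordinate functions on its normalization. They have the same degree $\delta$. By the Riemann--Hurwitz formula, $p$ has at most $2 \delta$ critical points, counted with multiplicities.

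Call a connected component of the preimage under $p$ of one of the disks \emph{bad} if $p$ is not injective on it or if it meets $q^{-1}(\lbrace 0, 1, \infty \rbrace)$. A component on which $p$ has degree $e \geq 2$ contains at least $e -1 \geq e/2$ critical points. Hence the degrees of $p$ on the bad components add up to at most $4 \delta +3 \delta < 8 \delta$, so some component is not bad. It follows that $\mathcal{C}$ contains the graph of a holomorphic map $h$ that is defined on one of the disks and omits $0$, $1$ and $\infty$. Since $f^{\circ j} \circ h = f^{\circ j}$, we have $h^{*} \mu_{f} = \mu_{f}$ on this disk.

If there were infinitely many such curves, we would get pairwise distinct maps $h_{n}$ of this kind on the same disk. By Montel's theorem, we may assume that they converge to a map $h$. As $\mu_{f}$ has continuous potentials, $h^{*} \mu_{f} = \mu_{f}$ on the disk, and in particular $h$ is not constant. Near a point of $\mathcal{J}_{f}$ that is not critical for $h$, the maps $h^{-1} \circ h_{n}$ satisfy the assumptions of Proposition~\ref{proposition:levin} for $n$ large. Thus, $h_{n} = h$ for all large $n$, which is a contradiction.

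Now let $S_{j}$ be the set of non-exceptional maps $f$ of degree $d$ such that $\Delta_{j}(f)$ has a component of genus at most $1$ that is not contained in $\Delta_{j -1}(f)$. This set is constructible: after stratifying the parameter space and passing to finite covers, the components of the curves in an algebraic family can be separated and normalized simultaneously. Applying $(f, f)$ to such a component shows that $S_{j +1} \subset S_{j}$. By the first part of the proof, $\bigcap_{j} S_{j} = \varnothing$. The Zariski closures of the sets $S_{j}$ are eventually equal to a fixed closed set, and each $S_{j}$ then contains a dense Zariski open subset of it. By Baire's theorem, this closed set is empty. Therefore, $S_{J} = \varnothing$ for some $J$.
\end{proof}

The next lemma is due to Pakovich~\cite{P2020b}. We include a proof for completeness. From now on, $x$ is an indeterminate and $K_{i} = \C(f^{\circ i}(x))$ for $i \geq 0$.

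\begin{lemma}
\label{lemma:left}
For all $d \geq 2$ and $D \geq 1$, there exists $N \geq 1$ such that, if $f$ has degree $d$ and $f^{\circ n} = V \circ U$ with $\deg V \leq D$ and $n \geq N$, then $U = U_{0} \circ f^{\circ (n -N)}$ for some rational map $U_{0}$.
\end{lemma}

\begin{proof}
Set $M = \C(U(x))$ and $\delta_{i} = [M K_{i} : K_{i}]$, so that $1 = \delta_{0} \leq \dotsb \leq \delta_{n} \leq D$. By L\"{u}roth's theorem, the extension $M K_{i}/K_{i}$ is given by a rational map $V_{i}$ of degree $\delta_{i}$, which we view as a branched covering of $\Ch$. If $i < i'$ and $\delta_{i} = \delta_{i'}$, then the normalized pullback of $V_{i'}$ by $f^{\circ (i' -i)}$ is connected and isomorphic to $V_{i}$.

Choose $s$ such that $2^{s} \geq 2D$, and suppose that $\delta_{i} = \delta_{i +s}$. If some critical value of $V_{i +s}$ were not a critical value of $f^{\circ s}$, then its $d^{s}$ preimages under $f^{\circ s}$ would be critical values of $V_{i}$. This is impossible, since $V_{i}$ has at most $2D -2$ critical values. Thus, $V_{i +s}$ is branched only over the critical values of $f^{\circ s}$, of which there are at most $s (2d -2)$. In each degree up to $D$, there are at most $Q = (D!)^{s (2d -2)}$ isomorphism classes of such coverings.

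Suppose that $\delta_{i}$ takes the same value $\delta > 1$ at $s +Q +1$ consecutive indices. Then $V_{i}$ and $V_{i'}$ are isomorphic for two of these indices $i < i'$. Hence $V_{i'}$ is isomorphic to its pullback by $f^{\circ (i' -i)}$, so its pullback by any iterate of $f$ is connected. But $M K_{i'} \subset K_{0}$, so its pullback by $f^{\circ i'}$ has a component of degree $1$. This contradicts $\delta > 1$.

Therefore, $\delta_{i} > 1$ for at most $N = D (s +Q)$ indices. If $n \geq N$, we get $\delta_{n -N} = 1$, which means that $M \subset K_{n -N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:decomposition}]
Set $M = \C(U(x))$, and let $n_{0} \leq n$ be the least index such that $K_{n_{0}} \subset M$. Then $f^{\circ n_{0}} = V_{0} \circ U$ and $V = f^{\circ (n -n_{0})} \circ V_{0}$ for some rational map $V_{0}$. By Lemma~\ref{lemma:left}, it suffices to prove that $\deg V_{0} \leq d^{4 J}$, where $J$ is given by Lemma~\ref{lemma:genus}. This is clear if $n_{0} < J$, so assume that $n_{0} \geq J$.

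Write $M K_{n_{0} -J} = \C(t)$, with $U(x) = S(t)$ and $f^{\circ (n_{0} -J)}(x) = R(t)$. Then \[ f^{\circ J} \circ R = V_{0} \circ S \quad \text{and} \quad \deg S \leq [K_{n_{0} -J} : K_{n_{0}}] = d^{J} \, \text{.} \] By the minimality of $n_{0}$, the function $f^{\circ (J -1)} \circ R$ is not a rational function of $S$. Hence the set $\lbrace (z, z') : S(z) = S(z') \rbrace$ has a component $\mathcal{W}$ whose image $\mathcal{C}$ under $(R, R)$ is not contained in $\Delta_{J -1}(f)$. The curve $\mathcal{C}$ is a component of $\Delta_{J}(f)$, so it has genus at least $2$, while $\mathcal{W}$ has genus at most $(d^{J} -1)^{2}$. By the Riemann--Hurwitz formula, the map $\mathcal{W} \rightarrow \mathcal{C}$ has degree at most $d^{2 J}$. Moreover, the first coordinate has degree at most $d^{J}$ on $\mathcal{C}$. The function $(z, z') \mapsto R(z)$ thus has degree at most $d^{3 J}$ on $\mathcal{W}$. It follows that $\deg R \leq d^{3 J}$, and hence $\deg V_{0} \leq d^{4 J}$.
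\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:julia}]
Let $(F, \theta)$, $L$, $\sigma$, $G$ and $E$ be attached to $f$ as in the previous subsection, and set $e = \lvert G \rvert !$. Then $\sigma^{e}$ centralizes $G$. For each subgroup $H$ of $G$, write $E^{H} = \C(v_{H})$ and $\sigma^{e}(v_{H}) = g_{H}(v_{H})$. The number of the maps $g_{H}$ and their degree $d^{e}$ are bounded in terms of $d$.

Suppose that $g$ is non-exceptional and that $g^{\circ a}$ is intertwined with $f^{\circ b}$. The pair $(F^{\circ b}, \theta)$ is a lift of $f^{\circ b}$, with limit field $(L, \sigma^{b})$ and with the same group $G$ and model $E$. Apply Lemma~\ref{lemma:fixed} to $f^{\circ b}$ and $g^{\circ a}$ to get $z$, $\tau$ and $H$. As $\tau$ and $\sigma$ share a positive power, there are $k, r \geq 1$ and rational maps $U, V$ such that \[ \sigma^{e k}(z) = g^{\circ r}(z) = U(v_{H}) \quad \text{and} \quad \sigma^{e k}(v_{H}) = V(z) \, \text{.} \] We deduce that $U \circ g_{H}^{\circ k} = g^{\circ r} \circ U$ and $V \circ U = g_{H}^{\circ 2 k}$. In particular, $g_{H}$ is non-exceptional and $\mathcal{J}_{g} = U(\mathcal{J}_{g_{H}})$.

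By Theorem~\ref{theorem:decomposition}, we have $U = U_{0} \circ g_{H}^{\circ i}$, where $U_{0}$ is a right factor of $g_{H}^{\circ N}$ and $N$ is bounded in terms of $d$. Thus, $\mathcal{J}_{g} = U_{0}(\mathcal{J}_{g_{H}})$. Up to postcomposition with a M\"{o}bius transformation, $U_{0}$ is determined by an intermediate field of an extension of degree $d^{e N}$, and the number of these fields is bounded in terms of $d$. This proves the corollary.
\end{proof}

\end{document}
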